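\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ind}{index}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\cS}{\mathcal{S}}

\title{Strong colorings in every finite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2010 \emph{MSC}. 03E02, 03E10}

\begin{document}
\begin{abstract}
For every $n\geq 1$ we construct, in ZFC, a coloring $c:[\omega_n]^{n+1}\to\omega$ that takes every color on every uncountable subset of $\omega_n$. For $n\geq 2$ we show that the number of colors can be raised to $\omega_1$ exactly when the Chang conjecture $(\omega_n,\omega_1)\twoheadrightarrow(\omega_1,\omega)$ fails. This answers two questions stated by Todorcevic and Zhang, who obtained the first result for $n=3$ and the second in the presence of a weak Kurepa tree with $\omega_n$ branches.
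\end{abstract}
\maketitle

\section{Introduction}

Ramsey's theorem fails for uncountable sets, and the square-bracket relations of Erd\H{o}s, Hajnal and Rado \cite{EHR} measure the extent of the failure. Recall that $\kappa\not\to[\omega_1]^k_\theta$ holds if some $c:[\kappa]^k\to\theta$ satisfies $c''[\Gamma]^k=\theta$ for all uncountable $\Gamma\subseteq\kappa$. Under GCH, the Erd\H{o}s--Rado theorem gives $\omega_n\to(\omega_1)^n_\omega$. So $n+1$ is the lowest dimension in which ZFC could provide such a coloring of $\omega_n$ with infinitely many colors. For $\omega_1$ colors there is a further obstacle, the Chang conjecture $(\omega_n,\omega_1)\twoheadrightarrow(\omega_1,\omega)$. It says that every $f:[\omega_n]^{<\omega}\to\omega_1$ has countable range on the finite subsets of some uncountable set.

The relations $\omega_n\not\to[\omega_1]^{n+1}_{\omega_1}$ were proved in $L$ by Shore \cite{Shore}, and from square principles by Todorcevic \cite{T85}. In ZFC, Todorcevic proved $\omega_1\not\to[\omega_1]^2_{\omega_1}$ in \cite{T87}. In \cite{T94} he proved $\omega_2\not\to[\omega_1]^3_\omega$, and showed that $\omega_2\not\to[\omega_1]^3_{\omega_1}$ is equivalent to $(\omega_2,\omega_1)\not\twoheadrightarrow(\omega_1,\omega)$. Shelah \cite[Section 5]{Sh} showed that for each $n$ there is some $m$ with $\omega_n\not\to[\omega_1]^m_\omega$.\footnote{The guide \cite[9.11(a)]{ShGuide} quotes this result with the exponent $n+1$. The statement announced in \cite[Section 5]{Sh} leaves the exponent unspecified, and \cite{TZ} lists the exponent $n+1$ as open.} A theorem of Raghavan and Todorcevic \cite{RT} on copies of the rationals gives $m=n+2$ when $\omega_n\leq 2^\omega$.

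The closest work to ours is the recent paper of Todorcevic and Zhang \cite{TZ}. They prove $\omega_3\not\to[\omega_1]^4_\omega$ in ZFC. They also extend the equivalence with Chang's conjecture to $\omega_n$, provided that there is a weak Kurepa tree with at least $\omega_n$ uncountable branches. In \cite[Section 10]{TZ} they ask whether both results hold for all $n$ with no additional hypothesis (see also \cite{Berg}). We show that they do.

\begin{theorem}\label{thm:main}
For every $n\geq 1$ there is $c:[\omega_n]^{n+1}\to\omega$ such that $c''[\Gamma]^{n+1}=\omega$ for every uncountable $\Gamma\subseteq\omega_n$.
\end{theorem}

\begin{theorem}\label{thm:chang}
For every $n\geq 2$, the relation $\omega_n\not\to[\omega_1]^{n+1}_{\omega_1}$ holds if and only if $(\omega_n,\omega_1)\not\twoheadrightarrow(\omega_1,\omega)$.
\end{theorem}

By the remark about GCH, one can neither lower the dimension nor raise the cardinal in Theorem~\ref{thm:main}.

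Let us describe the method. By a theorem of Kuratowski \cite{Kur}, one of any $n+1$ points of $\omega_n$ lies in the countable Skolem hull of the others. We replace this redundant point by a new one from which it can be recovered, repeat, and read a color from the number of repetitions. This device is due to Baumgartner \cite{B86} and Raghavan--Todorcevic \cite{RT}, who use $n+2$ points and recover the old point from a \emph{finite} set. With $n+1$ points the hull is infinite, and it may accumulate at the place we are trying to identify. When it does, we recover the accumulation point instead, by the square-bracket operation of \cite{T87}, and read the color from an oscillation of its ladder, in the manner of \cite[Chapter 8]{Tbook} and \cite{TZosc}. The main work is to arrange that one of the two procedures succeeds. From \cite{TZ} we also take the division into cases according to the tree generated by $\Gamma$, the use of splitting patterns to tell the cases apart, and the idea of cutting a branch at a level computed from the tuple.

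The sections have the following contents.
\begin{enumerate}
\item Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:pruning} sorts tuples into six types and uncountable sets into four cases.
\item Section~\ref{sec:tree} treats the two cases in which the tree alone suffices.
\item Section~\ref{sec:osc} proves an oscillation lemma and applies it when a single countable hull is dense enough.
\item Section~\ref{sec:walks} contains the main construction and completes both proofs.
\item Section~\ref{sec:questions} lists two questions.
\end{enumerate}

\section{Preliminaries and notation}\label{sec:prelim}

A set $X$ of ordinals \emph{accumulates} at $\delta>0$ if $\sup(X\cap\delta)=\delta$.

We prove the two theorems together by induction on $n$. The cases $n\leq 2$ are the results of \cite{T87,T94} quoted above. So fix $n\geq 3$ and $\theta\in\{\omega,\omega_1\}$. If $\theta=\omega_1$, assume that $f:[\omega_n]^{<\omega}\to\omega_1$ witnesses $(\omega_n,\omega_1)\not\twoheadrightarrow(\omega_1,\omega)$. Otherwise let $f=\emptyset$. The restrictions of a witness are witnesses at the smaller cardinals. So in either case the induction hypothesis gives, for $1\leq j<n$, a coloring $c_j$ witnessing $\omega_j\not\to[\omega_1]^{j+1}_\theta$.

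We shall define $c:[\omega_n]^{n+1}\to\omega_1$ so that $\theta\subseteq c''[\Gamma]^{n+1}$ for every uncountable $\Gamma$. Whenever a recipe for $c(a)$ breaks down, $c(a)=0$.

The first lemma is a version of an argument of Baumgartner \cite{B76}.

\begin{lemma}\label{lem:tree}
There are $j<n$ and distinct $b_\alpha\in 2^{\omega_j}$ $(\alpha<\omega_n)$ such that $T=\{b_\alpha\restriction\xi:\alpha<\omega_n,\ \xi<\omega_j\}$ has size $\aleph_j$.
\end{lemma}

\begin{proof}
Let $j$ be least with $2^{\aleph_j}\geq\aleph_n$. Then $|2^{<\omega_j}|=\aleph_m$ with $j\leq m<n$. By induction on $m\geq j$, a set of size $\aleph_m$ has a family of at most $\aleph_m$ subsets of size $\aleph_j$ that is cofinal under inclusion among such subsets. For $2^{<\omega_j}$, one member of this family must contain all proper initial segments of $\aleph_n$ many elements of $2^{\omega_j}$.
\end{proof}

The coloring depends on the following data.

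\begin{enumerate}[label=\textbf{D\arabic*}]
\item Take $j$, $\vec b$ and $T$ from Lemma~\ref{lem:tree}, and an injection $\ind:T\to\omega_j$. For $\alpha\neq\beta$, let $\Delta(\alpha,\beta)$ be the first coordinate at which $b_\alpha$ and $b_\beta$ differ. We say that $\alpha$ is \emph{left} of $\beta$, and $\beta$ is \emph{right} of $\alpha$, if $b_\alpha$ has value $0$ there.

\item For $\delta<\omega_n$ of cofinality $\omega$, take a cofinal subset $C_\delta=\{C_\delta(0)<C_\delta(1)<\cdots\}$ of $\delta$ of order type $\omega$.

\item Take a large regular $\vartheta$ and a well-ordering $\lhd$ of $\mathcal H_\vartheta$, the sets of hereditary size less than $\vartheta$. For $X\subseteq\omega_n$, the \emph{hull} $H(X)$ is the set of ordinals below $\omega_n$ definable in $(\mathcal H_\vartheta,\in,\lhd,\vec b,f)$ from parameters in $X$. Put $H_l(X)=H(X\cup\omega_l)$, so that $H_0=H$. If $s$ is finite, then $H(s)$ is countable and $H(s)\cap\omega_1$ is an ordinal. By the choice of $f$, for every uncountable $X$ and every $\tau<\theta$ there is a finite $s\subseteq X$ with $\tau\in H(s)$.

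\item For finite $s$, let $F(s)$ consist of $H(s)$ and its accumulation points. Enumerate $F(s)$ in type $\omega$, and let $F_m(s)$ be the set of its first $m$ elements. Put
\begin{align*}
[\alpha]^s_m&=\min(F_m(s)\setminus\alpha),\\
\nu_s(\sigma)&=\min\{m:\min(F(s)\setminus\sigma)\in F_m(s)\}.
\end{align*}
If $\delta\in F_m(s)$ is a limit ordinal, then $[\alpha]^s_m=\delta$ for all large $\alpha<\delta$. If $H(s)$ accumulates at $\eta$, then $\nu_s(\sigma)\to\infty$ as $\sigma$ increases to $\eta$.

\item\label{d:h} By the Hewitt--Marczewski--Pondiczery theorem \cite[2.3.15]{Eng}, a product of at most $2^{\aleph_0}$ separable spaces is separable. Take a dense subset $\{d_k:1\leq k<\omega\}$ of the product $\prod_{0<\nu<\omega_1}\nu$ of discrete spaces, and put $h_k(s)=d_k(H(s)\cap\omega_1)$. Thus if $\cS$ is a finite family of finite sets and $\tau<\omega_1$ lies in the hull of each, then for some $k\geq 1$ we have $h_k(s)=\tau$ for all $s\in\cS$.
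\end{enumerate}

For $1\leq l<n$, list definable functions $\phi_k^l$ $(k<\omega)$ so that for all finite $t$
\[
H_l(t)=\{\phi^l_k(t,\xi):k<\omega,\ \xi<\omega_l\},\qquad \phi^l_0(t,\xi)=\max(t\cup\{\omega_{n-1}\}).
\]
Define an injection $\pi=\pi^l_t:H_l(t)\to\omega_l$ by letting $\pi(y)$ be the least ordinal $\omega\cdot\xi+k$ with $\phi^l_k(t,\xi)=y$. For this $k$, the ordinal $\xi$ is the least solution of $\phi_k^l(t,\xi)=y$. Hence
\begin{equation}\label{eq:label}
\pi(y)\in H(t\cup\{y\})\quad\text{and}\quad y\in H(t\cup\{\pi(y)\}).
\end{equation}
Every $\beta<\omega_l$ is a subset of $H_{l-1}(\{\beta\})$. Therefore
\begin{equation}\label{eq:initial}
\pi(x)\leq\pi(y)\quad\text{implies}\quad x\in H_{l-1}(t\cup\{y\}).
\end{equation}

\begin{lemma}[Kuratowski \cite{Kur}]\label{lem:kur}
Let $l<m\leq n$ and let $A\subseteq\omega_m$ be finite and nonempty. There is $t\subseteq A$ with $\max A\in t$, $|t|\leq m-l$ and $A\subseteq H_l(t)$.
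\end{lemma}

\begin{proof}
For $l=m-1$ take $t=\{\max A\}$. To pass from $l$ to $l-1$, add to $t$ the member of $A$ with the largest value of $\pi^l_t$, and use \eqref{eq:initial}.
\end{proof}

Write $t(A,l)$ for the $\lhd$-least such $t$ when $m=n$. The next lemma turns the length of an orbit into a color. The hull of a tuple means the hull of its set of entries.

\begin{lemma}\label{lem:orbit}
Let $\Phi$ be a partial self-map, with no infinite orbit, of a set of finite tuples from $\omega_n$. There is a function $\Phi^*$ from this set to $\omega_1$ with the following property. If $\cS$ is a finite set of these tuples and $\tau<\omega_1$ lies in the hull of each, then there is $M\geq 1$ such that $\Phi^*(s)=\tau$ whenever $\Phi^M(s)\in\cS$.
\end{lemma}

\begin{proof}
Let $q:\omega\to\omega\setminus\{0\}$ take each value infinitely often. Let $\ell(s)$ be the number of times $\Phi$ can be applied to $s$, and put
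\[
\Phi^*(s)=h_{q(i)}\bigl(\Phi^{i^2}(s)\bigr),\quad\text{where } i=\lfloor\sqrt{\ell(s)}\rfloor.
\]
Given $\cS$ and $\tau$, take $k$ as in \ref{d:h}. Take $i$ with $q(i)=k$ that exceeds $\ell(s)$ for all $s\in\cS$, and let $M=i^2$. If $\Phi^M(s)\in\cS$, then $i^2\leq\ell(s)<(i+1)^2$, so $\Phi^*(s)=\tau$.
\end{proof}

\section{Types of tuples and basic pruning}\label{sec:pruning}

Let $a=\{a_0<\dots<a_n\}\subseteq\omega_n$. Divide $a\setminus\{a_n\}$ into \emph{blocks} according to the value of $\Delta(\cdot,a_n)$, and list the blocks in increasing order of this value. Each block is entirely left or entirely right of $a_n$. Recording the sides gives a word in the letters $\LL,\RR$, the \emph{word} of $a$. Call $a$ \emph{ascending} if $\Delta(a_0,a_n)<\Delta(a_{n-1},a_n)$.

\begin{definition}
The \emph{type} of $a$ is the first of the following clauses that holds, where $k$ ranges over the positive integers.
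\begin{enumerate}
\item $a$ is ascending, and its word begins with $\RR$ or equals $\LL^n$.
\item The word is $\RR$.
\item The word is $\RR\LL$ or $\RR\LL\LL$, and the last block is a singleton.
\item The word is $\LL^k$ or $\RR\LL^k$, and the last block is not a singleton.
\item The word is $\LL^k\RR$ or $\RR\LL^k\RR$.
\item The word begins with $\LL\RR$ and has length at least $3$.
\end{enumerate}
\end{definition}

We define $c$ on types (1) and (2) in Definition~\ref{def:12}, on type (3) in Definition~\ref{def:3}, and on types (4)--(6) in Definition~\ref{def:456}. These definitions use only the data of Section~\ref{sec:prelim}.

For the verification, fix an uncountable $\Gamma\subseteq\omega_n$ and a color $\tau<\theta$. Let $\lambda\leq\omega_j$ be least such that $\{b_\alpha\restriction\lambda:\alpha\in\Gamma\}$ is uncountable. It is a limit ordinal. Shrink $\Gamma$ so that it has order type $\omega_1$ and $\alpha\mapsto b_\alpha\restriction\lambda$ is injective on it. Then $\Delta''[\Gamma]^2$ is a cofinal subset of $\lambda$, so $\cf(\lambda)\leq\omega_1$.

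Let $S$ be the tree of those $u\in 2^{<\lambda}$ that are extended by $b_\alpha$ for uncountably many $\alpha\in\Gamma$. Its levels are countable. Call $\Gamma$ a \emph{comb} if $\cf(\lambda)=\omega_1$ and $S$ has a cofinal branch. For $x\in\Gamma$, a \emph{cone at $x$ of level $\sigma$} is an uncountable set of the form $\{z\in\Gamma:\Delta(x,z)=\sigma\}$. It is a \emph{left} or \emph{right} cone according to its side of $x$.

Fix a continuous $\in$-chain $\langle N_\xi:\xi<\omega_1\rangle$ of countable elementary submodels of $\mathcal H_\vartheta$ containing $\Gamma$, $\vec b$ and $\vec C$. Put $\lambda_\xi=\sup(N_\xi\cap\lambda)$. Note that $\Gamma\cap N_\xi$ is an initial segment of $\Gamma$.

\begin{lemma}\label{lem:cones}
Suppose that $\Gamma$ is not a comb and $x\in\Gamma\setminus N_\xi$. The cones at $x$ with level in $N_\xi$ belong to $N_\xi$. Among them, both the left cones and the right cones have levels cofinal in $\lambda_\xi$.
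\end{lemma}

\begin{proof}
For $\sigma\in N_\xi\cap\lambda$ we have $b_x\restriction\sigma\in N_\xi$, by the minimality of $\lambda$. This gives the first assertion. Since $x\notin N_\xi$, it also gives $b_x\restriction\sigma\in S$.

Suppose that $\sigma_0\in N_\xi\cap\lambda$ and that no left cone at $x$ has level in $N_\xi\setminus\sigma_0$. Then for each $\sigma\in N_\xi\cap(\sigma_0,\lambda)$, the node $b_x\restriction\sigma$ is the leftmost extension of $b_x\restriction\sigma_0$ on level $\sigma$ of $S$, because that level is a subset of $N_\xi$. By elementarity, leftmost extensions exist on all levels and determine a cofinal branch $b\in N_\xi$. If $\cf(\lambda)=\omega_1$, then $\Gamma$ is a comb. If $\cf(\lambda)=\omega$, then $b=b_x\restriction\lambda$ and so $x\in N_\xi$. Both are contradictions. The argument for right cones is symmetric.
\end{proof}

If $\Gamma$ is not a comb, use the lemma to fix $u\in S\cap N_0$ such that
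\[
V=\{z\in\Gamma:u^\frown 0\subseteq b_z\}\quad\text{and}\quad U=\{z\in\Gamma:u^\frown 1\subseteq b_z\}
\]
are both uncountable. We place $\Gamma$ in the first of these cases that applies.
\begin{enumerate}[label=\textbf{(\Alph*)}]
\item $\Gamma$ is a comb.
\item $j\geq 1$ and $\cf(\lambda)=\omega$.
\item For some $\xi$, every co-countable subset of $U$ has a finite subset whose hull accumulates at $\lambda_\xi$.
\item None of the above holds.
\end{enumerate}
If $j=0$, then $\lambda=\omega$ and we are in case (C). So in case (D) we have $\cf(\lambda)=\omega_1$. In case (C) we drop an initial part of the chain so that $\xi=0$ is a witness, and we put $\eta=\lambda_0$.

\section{Stepping up along the tree}\label{sec:tree}

In this section $j\geq 1$. If $j=0$, we let $c$ be $0$ on types (1) and (2). For finite $t,p\subseteq\omega_n$ and $z<\omega_n$, put
\[
g(t)=\sup(H_{j-1}(t)\cap\omega_j)<\omega_j,\qquad \psi_p(z)=\ind\bigl(b_z\restriction g(p\cup\{z\})\bigr).
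\]
Define a partial map $\Psi$ on $[\omega_n]^{n+1}$ as follows. Suppose that $\Delta(\cdot,a_{n-1})$ attains its maximum on $H(a\setminus\{a_{n-1}\})\cap a_{n-1}$ at a unique point $x$, and that $x\notin a$. Then $\Psi(a)$ is the result of replacing $a_{n-1}$ by $x$. Since $x<a_{n-1}$, there is no infinite orbit.

\begin{definition}\label{def:12}
If $a$ has type (1), let $p=\{a_0,\dots,a_{n-j-1}\}$ and put
\[
c(a)=\begin{cases}
c_j(\psi_p''(a\setminus p)),&\text{if $\psi_p$ is injective on $a\setminus p$},\\
c_j(\{\Delta(a_i,a_n):n-j-1\leq i<n\}),&\text{otherwise.}
\end{cases}
\]
If $a$ has type (2), put $c(a)=\Psi^*(a)$.
\end{definition}

\begin{proposition}\label{prop:AB}
In cases \textup{(A)} and \textup{(B)}, $\tau\in c''[\Gamma]^{n+1}$.
\end{proposition}

\begin{proof}
\textbf{(A):} Let $b\in 2^\lambda$ be given by the branch, and let $\xi_\alpha$ be the first coordinate at which $b_\alpha$ and $b$ differ. Shrink $\Gamma$ so that $\xi_\alpha$ is defined and strictly increasing in $\alpha$, and $b(\xi_\alpha)$ is constant. Then $\Delta(\alpha,\beta)=\xi_\alpha$ for $\alpha<\beta$ in $\Gamma$, and every member of $[\Gamma]^{n+1}$ has type (1).

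If $\psi_p''\Gamma$ is uncountable for some $p\in[\Gamma]^{n-j}$, take an uncountable subset of $\Gamma$ above $p$ on which $\psi_p$ is injective, and apply the property of $c_j$ to its image.

Otherwise, for each $p$, only countably many $z$ lie in a countable fiber of $\psi_p\restriction\Gamma$. Recursively choose an uncountable $\Gamma'\subseteq\Gamma$ such that each $z\in\Gamma'$ lies in an uncountable fiber of $\psi_p\restriction\Gamma$ for all $p\in[\Gamma'\cap z]^{n-j}$. Take $a_0<\dots<a_{n-1}$ in $\Gamma'$ with $c_j(\{\xi_{a_i}:n-j-1\leq i<n\})=\tau$. Let $p$ consist of the first $n-j$ of them, and take $a_n>a_{n-1}$ in $\Gamma$ with $\psi_p(a_n)=\psi_p(a_{n-1})$. Then $c(a)=\tau$.

\textbf{(B):} Suppose first that $\sup(H(A)\cap\omega_j)\geq\lambda$ for some finite $A\subseteq\Gamma\setminus N_0$. We may assume $|A|\geq n$. Take a left cone $K$ at the leftmost point of $A$, with level above all of $\Delta''[A]^2$. By Lemma~\ref{lem:kur}, for each $z\in K$ above $A$ there is $p\in[A]^{n-j}$ with $A\subseteq H_{j-1}(p\cup\{z\})$, and hence $g(p\cup\{z\})\geq\lambda$. One $p$ works for all $z$ in an uncountable set $K'$, and $\psi_p$ is injective on $K'$. The union of $p$ with any $j+1$ points of $K'$ has type (1), so the property of $c_j$ gives the color $\tau$.

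Suppose now that there is no such $A$. Here we argue as in \cite{RT}. Take a finite $A\subseteq U\setminus N_0$ with $\tau\in H(A)$ and $|A|\geq n$. Take $\xi$ with $A\subseteq N_\xi$, and $\gamma\in V\setminus N_\xi$. By Lemma~\ref{lem:kur} there is $s_0\in[A\cup\{\gamma\}]^{n+1}$ with $\gamma\in s_0$ and $\tau\in H(s_0)$. We construct sets $s_i$, each consisting of $\gamma$ and $n$ points of $U\cap N_\xi\setminus N_0$, such that $\Psi(s_{i+1})=s_i$. They all have type (2), so Lemma~\ref{lem:orbit} finishes the proof.

Given $s_i$, choose $x\in s_i\setminus\{\gamma\}$ with $x\in H(s_i\setminus\{x\})$. Choose a cone at $x$ whose level $\sigma\in N_0$ is above $\sup(H(s_i)\cap\omega_j)$. It is a subset of $U$. Take a point $x'\in N_\xi$ of this cone above $s_i\setminus\{\gamma\}$, and replace $x$ by $x'$ to get $s_{i+1}$. For $y\in H(s_i)$ other than $x$ we have $\Delta(x,y)<\sigma$, and so $\Delta(x',y)<\sigma=\Delta(x',x)$. Thus $\Psi(s_{i+1})=s_i$.
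\end{proof}

\section{Oscillation and dense hulls}\label{sec:osc}

From now on $\Gamma$ is in case (C) or (D). Let $\varepsilon=\sup\Gamma$ in case (C), and $\varepsilon=\lambda$ in case (D). The ordinals $\varepsilon_\xi=\sup(N_\xi\cap\varepsilon)$ form a club in $\varepsilon$. Define decreasing clubs $D_\rho\subseteq\varepsilon$ for $\rho<\omega_1$ as follows. Let $D_0=\{\varepsilon_\xi:\xi\text{ is a nonzero limit ordinal}\}$, take intersections at limit stages, and put $\varepsilon_\xi\in D_\rho$ into $D_{\rho+1}$ if
\begin{center}
$W\cap D_\rho$ accumulates at $\varepsilon_\xi$ for every stationary $W\subseteq\varepsilon$ in $N_\xi$.
\end{center}
In particular $D_\rho$ accumulates at each point of $D_{\rho+1}$.

\subsection{Reading a color from a ladder}
For a finite set $s$ and ordinals $\alpha<\delta$ with $\cf(\delta)=\omega$, compute in turn
\begin{gather*}
m=|C_\delta\cap\alpha|,\qquad \delta'=[C_\delta(m)]^s_m,\\
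k=\bigl|\{|C_{\delta'}\cap\beta|:\beta\in C_\delta\cap[\alpha,\delta')\}\bigr|,
\end{gather*}
and put $\val(s,\alpha,\delta)=h_k(s)$. This function does not depend on $\Gamma$.

\begin{lemma}\label{lem:val}
Suppose that $\varepsilon_0\leq\alpha<\delta^*<\delta_1$, where $\delta^*\in D_0$ and $\delta_1\in D_{\rho+1}$. Let $\cS$ be a finite family of finite sets $s$ with $\tau\in H(s)$ and $\delta^*\in F(s)$. Then there are arbitrarily large $\delta\in D_\rho\cap\delta_1$ such that $\val(s,\alpha,\delta)=\tau$ for all $s\in\cS$.
\end{lemma}

\begin{proof}
All stationary sets below are subsets of $\varepsilon$ consisting of ordinals of cofinality $\omega$. Call $(W,m)$ a \emph{stem} if $\{C_\delta(i):\delta\in W,\ i<m\}$ is bounded in $\varepsilon$, while $\{\delta\in W:C_\delta(m)>\beta\}$ is stationary for every $\beta<\varepsilon$.

For each stationary $W$ and each $m'$ there is a stem $(W',m)$ with $W'\subseteq W$ and $m>m'$. Indeed, by pressing down we may assume that $C_\delta(m')$ is bounded on $W$. Since $\cf(\varepsilon)=\omega_1$, there is a least $m$ such that $C_\delta(m)$ cannot be made bounded by removing a nonstationary part of $W$. Then $m>m'$, and removing a nonstationary part makes $C_\delta(m-1)$ bounded.

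Take $k\geq 1$ as in \ref{d:h}, and a stem $(W_0,m_0)\in N_0$ with $\delta^*\in F_{m_0}(s)$ for all $s\in\cS$. Write $\delta^*=\varepsilon_\xi$. Choose $\xi_1<\dots<\xi_k<\xi$ and $\alpha_i\in N_{\xi_i}\cap\varepsilon$ so that the intervals $J_i=(\alpha_i,\varepsilon_{\xi_i})$ satisfy the following.
\begin{itemize}
\item They miss $C_{\delta^*}$, and a point of $C_{\delta^*}$ lies between any two of them.
\item $J_1$ lies above $\alpha$ and above $F_{m_0}(s)\cap\delta^*$ for all $s\in\cS$.
\end{itemize}
For $1\leq i\leq k$, use elementarity to find a stem $(W_i,m_i)\in N_{\xi_i}$ with $m_i>m_{i-1}$ and $W_i\subseteq\{\delta\in W_{i-1}:C_\delta(m_{i-1})>\alpha_i\}$. Let $W=\{\delta\in W_k:C_\delta(m_k)>\delta^*\}$.

If $\delta\in W$, then the first $m_0$ points of $C_\delta$ are below $\varepsilon_0$, the points $C_\delta(m)$ with $m_{i-1}\leq m<m_i$ are in $J_i$, and the rest are above $\delta^*$. So the computation of $\val(s,\alpha,\delta)$ yields $m_0$, $\delta^*$ and $k$, and its value is $\tau$. Finally $W\in N_{\xi+1}$ is stationary, so $W\cap D_\rho$ accumulates at $\delta_1$.
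\end{proof}

\subsection{Positions and bases}
Put $\mu_l=\omega^{4l+1}$ (ordinal exponentiation), and fix $\bar\delta=\varepsilon_{\bar\xi}\in D_{\mu_{n-1}}$. We now choose the top point $\gamma$ of our tuple, a set $P\subseteq\Gamma\cap\gamma$, a finite $A_0\subseteq P$, and a notion of \emph{position}.

\textbf{(C):} Take a finite $A_0\subseteq U\setminus\bar\delta$ whose hull contains $\tau$ and accumulates at $\eta$. Take $\gamma\in V$ above $A_0$ such that $U\cap[\bar\delta,\gamma)$ is infinite. Let $P=U\cap\gamma$ and $\pos(z)=z$. A cone at $\gamma$ is \emph{admissible} if its level is in $N_0$ and exceeds $\dom(u)$. By Lemma~\ref{lem:cones}, the admissible cones on either side have levels cofinal in $\eta$, and each admissible cone accumulates at every $\varepsilon_\xi$.

\textbf{(D):} As (C) fails, there is $\zeta>\bar\xi$ such that
\begin{equation}\label{eq:thin}
\text{$H(s)$ does not accumulate at $\varepsilon_\xi$ for finite $s\subseteq U\setminus N_\zeta$ and $\xi\leq\bar\xi$.}
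\end{equation}
For each uncountable $K\subseteq U$ in $N_\zeta$, choose a nonempty finite $A_K\subseteq K\setminus N_\zeta$ with $\tau\in H(A_K)$. Take $\gamma\in U$ above all the sets $A_K$. Let $P$ and $P'$ consist of the points of $(U\cap\gamma)\setminus N_\zeta$ that are left and right of $\gamma$, respectively. Let $\pos(z)=\Delta(z,\gamma)$. By Lemma~\ref{lem:cones}, both $\pos''P$ and $\pos''P'$ accumulate at $\varepsilon_\xi$ for all $\xi\leq\zeta$. Let $A_0=A_K$ for some left cone $K$ at $\gamma$ with level in $N_\zeta\setminus\bar\delta$.

In both cases $\pos(z)\in H(\{z,\gamma\})$, the set $\pos''P$ accumulates at every $\varepsilon_\xi\leq\bar\delta$, the points of $A_0$ have positions at least $\bar\delta$, and $\tau\in H(A_0)$.

\begin{definition}
For $l<n$, an \emph{$l$-base} is a triple $(A,I,\rho)$ such that
\begin{itemize}
\item $I=(\alpha,\delta)$, where $\varepsilon_0\leq\alpha<\delta\leq\bar\delta$ and $\delta\in D_{\rho+\mu_l}$;
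\item $A$ is finite, $A_0\cup\{\gamma\}\subseteq A\subseteq P\cup\{\gamma\}$, and $\pos(z)\geq\delta$ for all $z\in A\setminus\{\gamma\}$;
\item $H_l(A)$ accumulates at every point of $D_\rho\cap I$.
\end{itemize}
\end{definition}

The set $H_{n-1}(\{\gamma\})$ includes $\gamma\cup\omega_{n-1}$, and hence $\bar\delta$. So the triple $(A_0\cup\{\gamma\},(\varepsilon_0,\bar\delta),0)$ is an $(n-1)$-base. For the rest of the proof, fix an $l$-base $(A,I,\rho)$ with $l$ \emph{as small as possible}.

\subsection{The case $l=0$}

\begin{definition}\label{def:3}
Let $a$ have type (3) and last block $\{z\}$. Put $s=a\setminus\{z\}$, $m=\nu_s(\Delta(z,a_n))$ and $\delta=[z]^s_m$.
\begin{enumerate}[label=(\alph*)]
\item If the word is $\RR\LL\LL$, let $c(a)=\val(s,a_0,\delta)$.
\item If the word is $\RR\LL$, put
\[
m'=|C_\delta\cap z|,\qquad m''=\max\{\nu_s(\Delta(z,x)):x\in F_{m'}(s)\},
\]
and let $c(a)=\val(s,\max(C_\delta\cap z),[z]^s_{m''})$.
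\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:zero}
If $l=0$, then $\tau\in c''[\Gamma]^{n+1}$.
\end{proposition}

\begin{proof}
By \eqref{eq:thin} we are in case (C). Apply Lemma~\ref{lem:kur} to $A$, and add points of $U\cap[\bar\delta,\gamma)$ if necessary. This gives a set $s$ with $A\subseteq H(s)$ that consists of $\gamma$ and $n-1$ points of $P$ above $I$. Note that $D_\rho\cap I\subseteq F(s)$.

\textbf{(a):} Suppose that some admissible left cone contains a point $y\in I\setminus H(s)$. By Lemma~\ref{lem:kur}, some point of $s\cup\{y\}$ other than $\gamma$ is in the hull of the others. It is not $y$. Removing it leaves a set $s'$ with $H(s')\supseteq H(s)$, consisting of $y$, $\gamma$ and $n-2\geq 1$ points of $P$. By Lemma~\ref{lem:val} there is $\delta\in D_\rho\cap I$ above $y$ with $\val(s',y,\delta)=\tau$. Take an admissible left cone of level $\sigma>\Delta(y,\gamma)$ such that $\delta\in F_m(s')$ for $m=\nu_{s'}(\sigma)$. Take $z\in(y,\delta)$ in this cone with $[z]^{s'}_m=\delta$. Then $s'\cup\{z\}$ has type (3), word $\RR\LL\LL$ and color $\tau$.

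\textbf{(b):} Otherwise, $K\cap I\subseteq H(s)$ for every admissible left cone $K$. Fix $\delta\in D_{\rho+2}\cap I$. Take an admissible left cone $K$, of level $\sigma$, such that $\delta\in F_m(s)$ for $m=\nu_s(\sigma)$. Pick $x\in K\cap I$, so that $x\in H(s)\setminus N_0$. Choose $\delta_1\in D_{\rho+1}\cap\delta$ so large that, with $\alpha=\max(C_\delta\cap\delta_1)$ and $m'=|C_\delta\cap\delta_1|$,
\[
\alpha\in I,\qquad [\alpha]^s_m=\delta,\qquad x\in F_{m'}(s).
\]
By Lemma~\ref{lem:val} there is $\delta_2\in D_\rho\cap(\alpha,\delta_1)$ with $\val(s,\alpha,\delta_2)=\tau$.

Take a cone $K_1$ at $x$, of level $\sigma_1\in N_0$ above $\sigma$, such that $\delta_2\in F_{\nu_s(\sigma_1)}(s)$. Then $K_1\subseteq K$. Now consider the cones at some point of $K_1\setminus N_0$ whose levels are in $N_0$ and above $\sigma_1$. They are determined by infinitely many pairwise incomparable nodes of $S$. One of these nodes is not extended by any $b_y$ with $y\in F_{m'}(s)$. Let $K_2\subseteq K_1$ be its cone. For each $y\in F_{m'}(s)$, the function $\Delta(\cdot,y)$ is constant on $K_2$, with value below $\eta$. So
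\[
m''=\max\{\nu_s(\Delta(z,y)):y\in F_{m'}(s)\}
\]
is the same for all $z\in K_2$, and $m''\geq\nu_s(\sigma_1)$. Since $K_2\in N_0$, we can take $z\in K_2\cap(\alpha,\delta_2)$ with $[z]^s_{m''}=\delta_2$. Then $s\cup\{z\}$ has type (3), word $\RR\LL$ and color $\val(s,\alpha,\delta_2)=\tau$.
\end{proof}

\section{Walking in a hull}\label{sec:walks}

It remains to prove the following.

\begin{proposition}\label{prop:positive}
If $l\geq 1$, then $\tau\in c''[\Gamma]^{n+1}$.
\end{proposition}

We arrange $H_l(A)$ into a well-founded tree, which has large rank because $l$ is minimal. We then repeatedly replace a redundant node by one of its descendants. The points of $\Gamma$ enter as leaves hanging below the current nodes.

\subsection{Walks}
In this subsection and the next, $1\leq l<n$ and the finite set $t$ are arbitrary. Put $Y=H_l(t)$ and $\pi=\pi^l_t$. The \emph{root} is $y_0=\max(t\cup\{\omega_{n-1}\})$, which is the $\pi$-least point of $Y$. The \emph{nodes} are the points $y\leq y_0$ of $Y$. By analogy with \cite{T87}, the \emph{walk} to $\alpha\leq y_0$ is the sequence $y_0>y_1>\cdots$ in which $y_{i+1}$ is the $\pi$-least point of $Y\cap[\alpha,y_i)$. It ends at $\min(Y\setminus\alpha)$.

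Write $x\preceq y$ if $x$ is on the walk to the node $y$. This is a tree order, and we speak of ancestors, children, and the depth $|y|$ of a node. Let $I_y$ be the set of $\alpha$ whose walk passes through $y$. We use three facts.

\begin{enumerate}[label=\textbf{W\arabic*}]
\item $\alpha\in I_y$ if and only if $\alpha\leq y$ and $y$ is $\pi$-least in $Y\cap[\alpha,y]$. So $I_y$ is an interval with maximum $y$.
\item\label{w:def} Every node on the walk to $\alpha$ belongs to $H(t\cup\{\alpha\})$. Indeed, for a suitable $k$, we have $y_{i+1}=\phi^l_k(t,\xi)$ where $\xi$ is least with $\phi^l_k(t,\xi)\in[\alpha,y_i)$.
\item\label{w:child} A child $y$ of $w$ is $\pi$-least in $Y\cap[y,w)$, so $\pi$ is increasing on the children of $w$. Hence, for $\alpha\in I_w\cap w$, the walk to $\alpha$ steps from $w$ to its least child $y\geq\alpha$.
\end{enumerate}

If $Y$ accumulates at $\delta\leq y_0$, let $w(\delta)$ be the deepest node $w$ such that $I_w\supseteq(\alpha,\delta]$ for some $\alpha<\delta$. For all large $\alpha<\delta$, the walk to $\alpha$ steps from $w(\delta)$ to a node in $[\alpha,\delta)$. In particular, the children of $w(\delta)$ accumulate at $\delta$.

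\subsection{The coloring}
Let $a$ have type (4), (5) or (6). We extract the following from $a$.
\begin{itemize}
\item In types (4) and (5), $A'$ consists of $a_n$ and, if the word begins with $\RR$, the first block. Here $\pos(z)=z$.
\item In type (6), $A'$ consists of $a_n$ and all left blocks except the first. Here $\pos(z)=\Delta(z,a_n)$.
\item $z_1,\dots,z_k$ lists $a\setminus A'$ in strictly increasing order of position.
\item $l$ is least such that $H_l(A')$ meets $[\pos(z_1),\pos(z_k))$, and $t=t(A',l)$. Walks refer to this $l$ and $t$.
\item $z^+$ is the last node on the walk to $\pos(z)$, and $r$ is the deepest node with $r\preceq z_e^+$ for all $e$.
\end{itemize}

A \emph{state} is a $k$-tuple $\vec y$ of nodes. Put $s(\vec y,e)=A'\cup\{y_d:d\neq e\}$. The index $e$ is \emph{leading} if $|y_e|>|y_d|$ for all $d\neq e$. If $e$ is leading, let $\Phi(\vec y)$ be the result of replacing $y_e$ by its deepest proper ancestor in $H(s(\vec y,e))$. Define $\Phi_m(\vec y)$ in the same way, with $F_m(s(\vec y,e))$ in place of the hull. These partial maps lower the sum of the depths. When applying Lemma~\ref{lem:orbit} to $\Phi$, we regard the points of $A'$ as further, fixed entries of each state.

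\begin{definition}\label{def:456}
Start with the state $\vec y=(z_1^+,\dots,z_k^+)$. If $a$ has type (4) or (6), let $c(a)=\Phi^*(\vec y)$. If $a$ has type (5) and last block $\{z_e\}$, proceed as follows.
\begin{enumerate}[label=(\roman*)]
\item Put $\sigma=\Delta(z_e,a_n)$, $s=s(\vec y,e)$ and $\delta=[z_e]^s_{\nu_s(\sigma)}$. Replace $y_e$ by $w(\delta)$.
\item If the leading index is now some $d\neq e$, put
\[
\eta'=[\sigma]^{s(\vec y,d)}_{|y_d|},\qquad m_i=|C_{\eta'}\cap\Delta(z_i,a_n)|\quad(i\neq e).
\]
\item As long as the leading index $i$ differs from $e$, apply $\Phi_{m_i}$ to the current state if $m_i>|y_{i'}|$ for all $i'\neq i$, and apply $\Phi$ otherwise.
\item When $e$ is leading, output $c(a)=\val(s(\vec y,e),\min I_r,\delta)$.
\end{enumerate}
\end{definition}

\subsection{The tree has large rank}
We return to the $l$-base $(A,I,\rho)$, now with $l\geq 1$, and use the walks given by $l$ and $t=t(A,l)$. Thus $\gamma\in t$ and $Y=H_l(A)$. For $\beta<\omega^4$ put
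\[
\rho_\beta=\rho+(\mu_{l-1}+1)\cdot\beta,\qquad E_\beta=D_{\rho_\beta}\cap I.
\]
Since $\rho_\beta<\rho+\mu_l$, these decreasing sets are nonempty. The node $w(\delta)$ is defined for every $\delta\in E_0$.

\begin{lemma}\label{lem:descent}
Let $\delta\in E_{\beta+1}$ and $\alpha<\delta$. There are a child $y$ of $w(\delta)$ and $\delta'\in E_\beta$ such that $I_y\subseteq(\alpha,\delta)$, $y\preceq w(\delta')$, and $H_{l-1}(A)$ does not accumulate at $\delta'$.
\end{lemma}

\begin{proof}
Increasing $\alpha$, assume that $\alpha\in I$ and that $\alpha$ is a child of $w(\delta)$. Choose $\delta_1\in D_{\rho_\beta+\mu_{l-1}}\cap(\alpha,\delta)$, and $z\in P$ with $\delta_1<\pos(z)<\delta$. The least child of $w(\delta)$ that is at least $\pos(z)$ lies in $H(t\cup\{z\})$, by \ref{w:def} and \ref{w:child}. So by \ref{w:child} and \eqref{eq:initial}, all children of $w(\delta)$ below $\delta_1$ lie in $X=H_{l-1}(A\cup\{z\})$.

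The triple $(A\cup\{z\},(\alpha,\delta_1),\rho_\beta)$ is not an $(l-1)$-base. Hence $X$ fails to accumulate at some $\delta'\in D_{\rho_\beta}\cap(\alpha,\delta_1)$. Let $y$ be the least child of $w(\delta)$ with $y\geq\delta'$. By \ref{w:child}, the interval $I_y$ lies in $(\alpha,\delta)$ and contains $\delta'$ and all large ordinals below $\delta'$. So $y\preceq w(\delta')$.
\end{proof}

Applying the lemma to a point of $E_{\omega^3+1}$, fix $\delta^\circ\in E_{\omega^3}$ such that the node $r=w(\delta^\circ)$ has $I_r\subseteq I$, and fix a nonempty open interval $J\subseteq I_r$ with right endpoint $\delta^\circ$ that misses $H_{l-1}(A)$. Put $\alpha^\circ=\min I_r$.

A \emph{leaf} is a point with position in $J$ that belongs to an admissible left cone in case (C), or to $P\cup P'$ in case (D). For a leaf $z$ we have $z^+\in J$. If $\delta\in E_0\cap J$, then there are leaves $z$ with $w(\delta)\preceq z^+$ in every admissible left cone in case (C), and in both $P$ and $P'$ in case (D). In case (C), the \emph{number} of an admissible cone of level $\sigma$ is $|C_\eta\cap\sigma|$. These numbers are unbounded on either side of $\gamma$.

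For a set $B$ of leaves write $B^+=\{z^+:z\in B\}$. If there is a finite set $B$ of leaves such that $H(A\cup B^+)$ accumulates at some $\delta^*\in E_0\cap J$, fix such $B$ and $\delta^*$. By \eqref{eq:thin} and \ref{w:def}, this can happen only in case (C). Also $B\neq\emptyset$, since $H(A)$ misses $J$. If there is no such set, leave $\delta^*$ undefined and let $B$ consist of a single leaf, taken from $P$ in case (D).

\subsection{The construction}
A \emph{configuration} consists of a set $A'$ with $t\subseteq A'\subseteq A$ and of $k=n+1-|A'|$ \emph{entries}. Entry $e$ has a leaf $z_e$ and a node $w_e\preceq z_e^+$, and the entries are indexed in increasing order of $\pos(z_e)$. Each entry is of one of two kinds.
\begin{itemize}
\item A \emph{frozen} entry has $z_e\in B$ and $w_e=z_e^+$.
\item An \emph{active} entry has $w_e=w(\delta_e)$ for a specified $\delta_e\in E_0$. Moreover $y\preceq w_e$ for a child $y$ of $r$ that is used by no other entry, and $I_y\subseteq J$ lies above $\pos''B$, and above $\delta^*$ if that is defined.
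\end{itemize}
We require that $k\geq 2$, that some entry is active, and that
\begin{equation}\label{eq:keep}
A\cup B^+\subseteq H(A'\cup\{w_1,\dots,w_k\}).
\end{equation}
A \emph{mixture} of the configuration is a state $\vec y$ with $y_e\in\{w_e,z_e^+\}$ for all $e$. By \ref{w:def}, the hull of $A'$ together with any mixture includes the hull in \eqref{eq:keep}.

By Lemma~\ref{lem:descent} applied to $\delta^\circ$, we can always create a \emph{fresh} active entry, beyond all existing ones, with $\delta_e\in E_{\omega^2\cdot(n+1)^2}$.

To obtain the first configuration, apply Lemma~\ref{lem:kur} to the image of $(A\setminus t)\cup B^+$ under $\pi$. By \eqref{eq:label}, the whole of $A\cup B^+$ is in the hull of $t$ and at most $l$ of these points. At least one of them is in $B^+$, because $H(A)$ misses $J$. Put those from $A$ into $A'$ along with $t$, and make those from $B^+$ into frozen entries. Since $|t|+l\leq n$, there is room for at least one more entry. Fill the remaining places with fresh ones.

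The construction proceeds in \emph{rounds}. In case (D), at the start of each round we choose the leaves of the active entries anew, so that $z_1\in P$ and $z_2,\dots,z_k\in P'$.

Here is one step. The points of $A'\setminus t$ and the nodes $w_e$ form a list of at least $l+1$ members of $Y$. By Lemma~\ref{lem:kur} and \eqref{eq:label}, some item of the list is in the hull of $t$ and the other items. Choose one. If it is a point of $A'\setminus t$ or the node of a frozen entry, we discard that point or entry, add a fresh entry, and begin a new round.

Otherwise it is the node of an active entry $e$. Put $\delta=\delta_e$,
\[
\hat s=A'\cup\{z_d^+:d\neq e\},\qquad \cS=\{s(\vec y,e):\vec y\text{ is a mixture}\}.
\]
For every $s\in\cS$ we have $A\cup B^+\cup\{w_e\}\subseteq H(s)\subseteq H(\hat s)$. There are three possibilities.
\begin{itemize}
\item $H(\hat s)$ does not accumulate at $\delta$. We put $\alpha=\sup(H(\hat s)\cap\delta)$ and make a \emph{plain move}.
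\item $H(\hat s)$ accumulates at $\delta$, and entry $e$ has not yet moved in this round. We choose an admissible left cone $K$ whose number $m$ exceeds all the depths $|z_d^+|$ and satisfies $w_e\in F_m(s)$ for all $s\in\cS$. We choose $\alpha<\delta$ above all the sets $F_m(s)\cap\delta$ for $s\in\cS$, and make a \emph{numbered move}.
\item $H(\hat s)$ accumulates at $\delta$, and entry $e$ has already moved in this round. The construction is \emph{blocked}, and we stop.
\end{itemize}
The last two possibilities occur only when $\delta^*$ is defined, and so only in case (C).

In a move of either kind we replace $\delta_e$ by some $\delta'$, and $w_e$ by $w(\delta')$, subject to the following.
\begin{enumerate}[label=\textbf{M\arabic*}]
\item\label{m:child} $y\preceq w(\delta')$ for a child $y$ of $w(\delta)$ with $I_y\subseteq(\alpha,\delta)$.
\item\label{m:depth} $|w(\delta')|$ exceeds all the depths $|z_d^+|$. In case (C), it also exceeds the numbers of all cones used so far, including $K$, and $\eta\in F_{|w(\delta')|}(s)$ for all $s\in\cS$.
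\item\label{m:val} If $\delta^*$ is defined, then $\val(s,\alpha^\circ,\delta')=\tau$ for all $s\in\cS$.
\end{enumerate}
We then choose a new leaf $z_e$ with $w(\delta')\preceq z_e^+$. In a numbered move it is taken from $K$. In a plain move it is taken from the cone of the old leaf in case (C), and from the side of the old leaf in case (D). Every step preserves \eqref{eq:keep}, since the item removed was redundant.

If $\delta\in E_{\beta+\omega}$, then a move can be made with $\delta'\in E_\beta$. Indeed, finitely many applications of Lemma~\ref{lem:descent} give $\delta_1\in E_{\beta+1}$ satisfying \ref{m:child} and \ref{m:depth}. Every large enough $\delta'\in E_\beta\cap\delta_1$ has $w(\delta_1)\preceq w(\delta')$, so it satisfies them too. If $\delta^*$ is defined, Lemma~\ref{lem:val} provides such a $\delta'$ that also satisfies \ref{m:val}.

A \emph{phase} begins at the start of each round and after each numbered move. There are at most $n+1$ rounds, each with at most $n$ numbered moves, so there are at most $(n+1)^2$ phases. At the start of a phase, take $M$ from Lemma~\ref{lem:orbit} for $\Phi$, $\tau$ and the set of current mixtures. If $M$ plain moves are made in the phase, the construction is \emph{complete}, and we stop.

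We must check that the supply of ordinals does not run out. In the $p$-th phase, $p\geq 1$, put $q=(n+1)^2-p$. We maintain that all $\delta_e$ lie in $E_{\omega^2\cdot(q+1)}$ when this phase begins. To do so, we take $\delta'\in E_{\omega^2\cdot q+\omega\cdot(M-i)}$ at its $i$-th move, $1\leq i\leq M$, which is possible by the observation above. Thus after finitely many steps the construction is complete or blocked.

\subsection{Recovering the construction from the tuple}

\begin{claim}\label{claim:data}
Suppose that $a$ consists of the set $A'$ of a configuration and, for each entry $e$, a point with position in $I_{w_e}\cap J$. Suppose that the coloring extracts this set $A'$ and this notion of position from $a$. Then it also extracts our $l$, $t$ and $r$.
\end{claim}

\begin{proof}
The positions lie in the intervals of at least two different children of $r$. So $Y=H_l(A')$ has a point between them, while $H_{l-1}(A')$ misses $J$. This identifies $l$. Since $t\subseteq A'\subseteq A\subseteq H_l(t)$, we have $t(A',l)=t$. The deepest common node of the walks is then $r$.
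\end{proof}

\begin{claim}\label{claim:undo}
Consider a move of entry $e$. Let $\vec y$ be a mixture of the configuration before the move, with $y_e=w_e$. Obtain $\vec x$ from $\vec y$ by replacing $y_e$ with any node $x_e\succeq w(\delta')$. Then $e$ is leading in $\vec x$. If the move is plain, then $\Phi(\vec x)=\vec y$. If it is numbered, with number $m$, then $\Phi_m(\vec x)=\vec y$.
\end{claim}

\begin{proof}
The first assertion follows from \ref{m:depth}. Let $s=s(\vec y,e)\in\cS$. The relevant set, $H(s)$ or $F_m(s)$, contains $w_e$ and misses $(\alpha,\delta)$. By \ref{m:child}, all ancestors of $x_e$ that are deeper than $w_e$ lie in $(\alpha,\delta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:positive}]
\textbf{The construction is complete.} In case (C), change the choice of the leaf in the very last move: take it from the cone of highest level occupied by the other leaves. Let $a=A'\cup\{z_1,\dots,z_k\}$.

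In case (C), the points of $A'\setminus\{\gamma\}$, if any, form the first block and are right of $\gamma$. They are larger than the leaves, so $a$ is not ascending if they are present. The other blocks are left blocks, and the last one is not a singleton. So $a$ has type (4). In case (D), the word is $\LL\RR^{k-1}$ followed by one $\LL$ for each block of $A'\setminus\{\gamma\}$. As $k\geq 2$ and $n\geq 3$, the type is (6).

In both cases Claim~\ref{claim:data} applies. By Claim~\ref{claim:undo}, used $M$ times, $\Phi^M(z_1^+,\dots,z_k^+)$ is a mixture of the configuration at the start of the last phase. Hence $c(a)=\tau$ by the choice of $M$.

\textbf{The construction is blocked.} We are in case (C), and $\delta^*$ is defined. Let $e$, $\delta$ and $\hat s$ be as in the blocking step. Number the moves of the last round consecutively. Let $q_0$ be the last move of entry $e$, which is the one that chose $\delta$, and let $q_1$ be the last move of all. For $q_0\leq q\leq q_1$, define a mixture $\vec y^{\,q}$ of the configuration after move $q$. Its $i$-th coordinate is $w_i$ if $i=e$ or if entry $i$ moves again later, and is $z_i^+$ otherwise. By \ref{m:depth}, the leading index of $\vec y^{\,q}$ is the entry that made move $q$.

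Choose an admissible \emph{right} cone whose level $\sigma$ is so large that
\begin{itemize}
\item $\sigma>\Delta(z_i,\gamma)$ for all $i$;
\item $\delta\in F_m(\hat s)$, where $m=\nu_{\hat s}(\sigma)$;
\item if $q_1>q_0$ and $d$ is the leading index of $\vec y=\vec y^{\,q_1}$, then $[\sigma]^{s(\vec y,d)}_{|y_d|}=\eta$.
\end{itemize}
The second condition can be met because $H(\hat s)$ accumulates at both $\delta$ and $\eta$. The third can be met by \ref{m:depth} for move $q_1$. Replace $z_e$ by a point of this cone that lies in $I_{w_e}\cap\delta$ and satisfies $[z_e]^{\hat s}_m=\delta$. Let $a=A'\cup\{z_1,\dots,z_k\}$. As before, $a$ is not ascending if $A'\neq\{\gamma\}$. So $a$ has type (5) and last block $\{z_e\}$, and Claim~\ref{claim:data} applies.

We follow Definition~\ref{def:456}. Step (i) finds $\delta$ and produces the state $\vec y^{\,q_1}$. If $q_1>q_0$, step (ii) finds $\eta'=\eta$, so $m_i$ is the number of the cone of $z_i$. We check that, for $q>q_0$, one application of step (iii) takes $\vec y^{\,q}$ to some $\vec y^{\,p}$ with $q_0\leq p<q$. Let $i$ be the entry that made move $q$.
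\begin{itemize}
\item Suppose that move $q$ is numbered. An entry makes at most one numbered move in a round, and plain moves keep its cone. So $m_i$ is the number used at move $q$, and it exceeds the depths of the other coordinates. Thus $\Phi_{m_i}$ is applied, and it gives $\vec y^{\,q-1}$ by Claim~\ref{claim:undo}.
\item Suppose that move $q$ is plain and $\Phi$ is applied. Again the result is $\vec y^{\,q-1}$.
\item Suppose that move $q$ is plain and $\Phi_{m_i}$ is applied. Then $m_i>|w(\delta)|$. By \ref{m:depth} for move $q_0$, the cone of $z_i$ was therefore chosen at a numbered move $q'>q_0$. That was the first move of entry $i$ in this round, so $q'<q$. No other entry moved between $q'$ and $q$, since by \ref{m:depth} its depth would then exceed $m_i$. So $\vec y^{\,q}$ and $\vec y^{\,q'-1}$ differ only in coordinate $i$. Claim~\ref{claim:undo} for move $q'$ gives $\Phi_{m_i}(\vec y^{\,q})=\vec y^{\,q'-1}$.
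\end{itemize}
Hence step (iii) ends at $\vec y^{\,q_0}$. By \ref{m:val} for move $q_0$,
\[
c(a)=\val(s(\vec y^{\,q_0},e),\alpha^\circ,\delta)=\tau.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:chang}]
Propositions~\ref{prop:AB}, \ref{prop:zero} and \ref{prop:positive} show that $\theta\subseteq c''[\Gamma]^{n+1}$ for every uncountable $\Gamma\subseteq\omega_n$. Changing all values outside $\theta$ to $0$ gives a witness to $\omega_n\not\to[\omega_1]^{n+1}_\theta$, which completes the induction. For $\theta=\omega$ this is Theorem~\ref{thm:main}. For $\theta=\omega_1$ it is one direction of Theorem~\ref{thm:chang}. Conversely, a witness to $\omega_n\not\to[\omega_1]^{n+1}_{\omega_1}$, extended by $0$ to all finite sets, refutes $(\omega_n,\omega_1)\twoheadrightarrow(\omega_1,\omega)$.
\end{proof}

\section{Concluding remarks and questions}\label{sec:questions}

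Together with the Erd\H{o}s--Rado theorem, Theorem~\ref{thm:main} shows that under GCH an uncountable cardinal $\kappa$ satisfies $\kappa\not\to[\omega_1]^{n+1}_\omega$ if and only if $\kappa\leq\omega_n$. Without GCH, larger cardinals are of interest. Our argument depends on Kuratowski's lemma and says nothing about them. By \cite[Section 9]{TZ}, the answer to the next question is positive when $n\geq 3$ and there is a weak Kurepa tree with $\kappa$ branches.

\begin{question}
Suppose that $\kappa>\omega_n$ and that some $f:[\kappa]^n\to\omega_1$ has uncountable range on every uncountable set. Does $\kappa\not\to[\omega_1]^{n+1}_{\omega_1}$ follow?
\end{question}

For $n=1$, the following question has a positive answer by a theorem of Moore \cite{Moore}.

\begin{question}
Is there $c:[\omega_n]^{n+1}\to\omega$ that takes every color on the increasing tuples from $\Gamma_0\times\dots\times\Gamma_n$, whenever the sets $\Gamma_i\subseteq\omega_n$ have order type $\omega_1$ and a common supremum?
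\end{question}

\begin{thebibliography}{EHR65}

\bibitem[Bau76]{B76}
J.~E. Baumgartner.
\newblock Almost-disjoint sets, the dense set problem and the partition calculus.
\newblock {\em Ann. Math. Logic}, 9(4):401--439, 1976.

\bibitem[Bau86]{B86}
J.~E. Baumgartner.
\newblock Partition relations for countable topological spaces.
\newblock {\em J. Combin. Theory Ser. A}, 43(2):178--195, 1986.

\bibitem[Ber25]{Berg}
J.~Bergfalk.
\newblock An introduction to higher walks.
\newblock {\em Zb. Rad. (Beogr.)}, 22(30):7--71, 2025.

\bibitem[EHR65]{EHR}
P.~Erd\H{o}s, A.~Hajnal, and R.~Rado.
\newblock Partition relations for cardinal numbers.
\newblock {\em Acta Math. Acad. Sci. Hungar.}, 16:93--196, 1965.

\bibitem[Eng89]{Eng}
R.~Engelking.
\newblock {\em General topology}.
\newblock Heldermann, Berlin, second edition, 1989.

\bibitem[Kur51]{Kur}
K.~Kuratowski.
\newblock Sur une caract\'erisation des alephs.
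\newblock {\em Fund. Math.}, 38:14--17, 1951.

\bibitem[Moo06]{Moore}
J.~T. Moore.
\newblock A solution to the $L$ space problem.
\newblock {\em J. Amer. Math. Soc.}, 19(3):717--736, 2006.

\bibitem[RT23]{RT}
D.~Raghavan and S.~Todorcevic.
\newblock Galvin's problem in higher dimensions.
\newblock {\em Proc. Amer. Math. Soc.}, 151(7):3103--3110, 2023.

\bibitem[She92]{Sh}
S.~Shelah.
\newblock Strong partition relations below the power set: consistency, was Sierpi\'nski right, II?
\newblock arXiv:math/9201244, 1992.

\bibitem[She99]{ShGuide}
S.~Shelah.
\newblock Analytical guide and updates for ``Cardinal Arithmetic''.
\newblock arXiv:math/9906022, 1999.

\bibitem[Sho74]{Shore}
R.~A. Shore.
\newblock Square bracket partition relations in $L$.
\newblock {\em Fund. Math.}, 84(2):101--106, 1974.

\bibitem[Tod85]{T85}
S.~Todorcevic.
\newblock Aronszajn trees and partitions.
\newblock {\em Israel J. Math.}, 52(1-2):53--58, 1985.

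\bibitem[Tod87]{T87}
S.~Todorcevic.
\newblock Partitioning pairs of countable ordinals.
\newblock {\em Acta Math.}, 159(3-4):261--294, 1987.

\bibitem[Tod94]{T94}
S.~Todorcevic.
\newblock Some partitions of three-dimensional combinatorial cubes.
\newblock {\em J. Combin. Theory Ser. A}, 68(2):410--437, 1994.

\bibitem[Tod07]{Tbook}
S.~Todorcevic.
\newblock {\em Walks on ordinals and their characteristics}, volume 263 of {\em Progress in Mathematics}.
\newblock Birkh\"auser, Basel, 2007.

\bibitem[TZ26a]{TZ}
S.~Todorcevic and J.~Zhang.
\newblock Stepping up to higher dimensions.
\newblock arXiv:2611.35292, 2026.

\bibitem[TZ26b]{TZosc}
S.~Todorcevic and J.~Zhang.
\newblock Strong colorings based on oscillations.
\newblock arXiv:2606.05790, 2026.

\end{thebibliography}
\end{document}
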